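\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Monotonicity for the fractional Allen-Cahn equation]{A monotonicity formula for the fractional Allen-Cahn equation in the classical perimeter regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider arbitrary solutions of the fractional Allen-Cahn equation of order $2\al\in(1,2)$ in $\R^n$. We prove that, under an energy bound in a single ball, the discrepancy decays like a power of the radius, and the energy in $B_r$ divided by $r^{n-1}$ is nondecreasing up to an error $Cr^{-\delta}$. As a consequence, entire solutions have a density at infinity. If it is finite their blow-downs are minimal cones, and if it is close to one they are one-dimensional.
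\end{abstract}
\maketitle

\section{Introduction}

This paper is about the growth of the energy of solutions to
\begin{equation}\label{AC}
(-\Delta)^\al u+F'(u)=0\quad\mbox{in }\Omega\subset\R^n,\qquad n\ge2,\quad \tfrac12<\al<1,
\end{equation}
where the potential $F\in C^3([-1,1])$ satisfies:
\begin{itemize}
\item $F>0$ in $(-1,1)$ and $F(\pm1)=F'(\pm1)=0$,
\item $F''(\pm1)>0$.
\end{itemize}
A \emph{solution in $\Omega$} is a measurable function $u:\R^n\to[-1,1]$ which is $C^2$ in $\Omega$ and satisfies \eqref{AC}.

In this range of $\al$ the rescaled energy $\Gamma$-converges to the classical perimeter \cite{G,SV}, and asymptotically flat minimizers are one-dimensional \cite{Sa2}. Minimizers, however, are a small part of the solutions related to minimal surfaces. Cinti, D\'avila and del Pino \cite{CDP}, following \cite{DMP}, constructed solutions which vanish on a helicoid, an unstable surface. One would like a theory for such general critical points.

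For the Laplacian this theory rests on the gradient bound of Modica \cite{M1}, which implies that $r^{1-n}$ times the energy in $B_r$ is nondecreasing. This monotonicity is the starting point of the convergence theorem of Hutchinson and Tonegawa \cite{HT}, and of the Allard-type theorem of Wang \cite{W}. For the fractional Laplacian, a bound of Modica type was found in dimension one \cite{CSM,CS1}; see \cite{DV} for a discussion. In higher dimensions, Cabr\'e and Cinti \cite{CC} obtained a monotonicity formula with the factor $r^{2\al-n}$. That is the correct power for $\al<1/2$, where it leads to stationary nonlocal minimal surfaces \cite{MSW}. For $\al=1/2$, see \cite{K}. For $\al>1/2$ it loses a factor $(R/r)^{2\al-1}$ between the radii $r<R$. In particular, it does not prevent the energy from concentrating at small scales. Here we obtain a formula with the sharp power $r^{1-n}$.

Let $U(x,y)$ be the Caffarelli-Silvestre extension of $u$ \cite{CaS}. With $a=1-2\al$, it satisfies $\dv(y^a\nabla U)=0$ for $y>0$ and $y^aU_y\to-c_\al(-\Delta)^\al u$ as $y\to0$, for a constant $c_\al>0$. The \emph{energy density} and the \emph{discrepancy} of $u$ are
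\begin{align*}
e&=F(u)+\frac1{2c_\al}\int_0^\infty y^a\big(U_y^2+|\nabla_xU|^2\big)dy,\\
\xi&=F(u)+\frac1{2c_\al}\int_0^\infty y^a\big(U_y^2-|\nabla_xU|^2\big)dy .
\end{align*}
Let $g$ be the increasing solution in $\R$ with limits $\pm1$, and let $\sigma$ be its total energy. A \emph{layer} is a function $g(v\cdot x+t)$ with $|v|=1$ and $t\in\R$. We set
$$\mu(A)=\int_Ae\,dx,\qquad \Theta(x,r)=\frac{\mu(B_r(x))}{\sigma\,\omega_{n-1}r^{n-1}},$$
where $\omega_{n-1}$ is the volume of the unit ball of $\R^{n-1}$. Our main result is the following.

\begin{theorem}\label{main}
For every $M>0$ there exist $\delta,C>0$, depending only on $n,\al,F$ and $M$, with the following property. Let $R\ge1$ and let $u$ be a solution in $B_{4R}$ with $\mu(B_{4R})\le MR^{n-1}$. Then, for $x\in B_R$ and $1\le r\le R$,
$$\Theta(x,r)\le C,\qquad \int_{B_r(x)}|\xi|\le Cr^{n-1-\delta},$$
and the function $r\mapsto\Theta(x,r)-Cr^{-\delta}$ is nondecreasing in $[1,R]$.
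\end{theorem}

No minimality, stability or symmetry is assumed, and the interface may have any multiplicity. We do not prove a pointwise sign for $\xi$, nor an exact monotonicity, and our constants are not explicit. But the error is summable over dyadic scales, which is what blow-down arguments need.

\begin{theorem}\label{cones}
Let $u$ be a solution in $\R^n$. Then $\Theta_\infty=\lim_{r\to\infty}\Theta(x,r)$ exists in $[0,\infty]$ and is independent of $x$. Suppose that it is finite. Then there are $C,\delta>0$ such that $\Theta(x,r)\le\Theta_\infty+Cr^{-\delta}$ for all $x\in\R^n$ and $r\geq1$. Moreover, every limit of the measures $A\mapsto\sigma^{-1}R^{1-n}\mu(RA)$ as $R\to\infty$ is the weight of a stationary integral cone of density $\Theta_\infty$.
\end{theorem}

\begin{theorem}\label{gap}
There exists $\eta_n>0$ such that every solution in $\R^n$ with $\Theta_\infty<1+\eta_n$ is either $\pm1$ or a layer.
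\end{theorem}

Theorem \ref{gap} is the fractional counterpart of the result in \cite{W}, and it holds in every dimension.

The proof replaces Modica's inequality by a geometric fact. Where the interface is touched by a ball of radius $\la$, the solution is $C/\la$-close to a layer. We find many such points by the method of sliding paraboloids of Savin \cite{Sa0,Sa1}; for its use on varifolds, see \cite{Sch}. We first prove a qualitative compactness result, in the style of \cite{HT}. Lacking density bounds, we work there with the stress tensor, as Bethuel \cite{B} did for planar systems. We exclude concentration by duality with Pucci's equation, an idea related to \cite{FS,Se}. The rate is then obtained by induction on the multiplicity, removing the outermost sheet at each step.

The remaining sections contain the following:
\begin{itemize}
\item Section 2 collects the basic identities and pointwise estimates.
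\item Section 3 studies the points where the interface is touched by large balls.
\item Section 4 contains the compactness result.
\item Section 5 gives the proof of Theorem \ref{main}.
\item Section 6 gives the proofs of Theorems \ref{cones} and \ref{gap}.
\end{itemize}

\section{Preliminaries}

We write $k=n-1$ and $x=(x',x_n)$. Balls of $\R^k$ are denoted by $B'_r$, and $A^t$ is the $t$-neighborhood of a set $A$. Constants depend on $n,\al,F$ and on the parameters indicated. Interior estimates for $(-\Delta)^\al$ can be found in \cite{FR}, and the standard facts on varifolds in \cite{Si}.

Fix $b\in(1/2,1)$ and $\kappa_0>0$ such that $F''(t)\ge\kappa_0$ for $2b-1\le|t|\le1$. By \cite[Theorems 2.4 and 2.7]{CS2}, $g$ exists, is unique up to translations, and satisfies $0<g'(t)\le C(1+|t|)^{-1-2\al}$. We normalize it by $g(0)=b$. For a solution $u$ we define
$$Z=\{x\in\Omega:|u(x)|\le b\},\qquad d=\dist(\cdot,Z),\qquad \m(A)=|A\cap\{d\le1\}|.$$
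We call $Z$ the \emph{interface}. The distance of $u$ from the layers is measured by
$$D(x)=\inf_{\ell\text{ layer}}\|u-\ell\|_x,\qquad \|v\|_x=\int_{\R^n}\frac{|v(z)|\,dz}{(1+|z-x|)^{n+2\al}} .$$
The function $D$ is bounded, and
\begin{equation}\label{shift}
\|v\|_x\le(1+|x-z|)^{n+2\al}\|v\|_z,\qquad D(x)\le(1+|x-z|)^{n+2\al}D(z).
\end{equation}
The \emph{stress tensor} is $T=eI-c_\al^{-1}\int_0^\infty y^a\nabla_xU\otimes\nabla_xU\,dy$.

\begin{lemma}\label{point}
\begin{itemize}
\item[(a)] Let $u$ be a solution in $B_\rho(x)$, $\rho\ge1$. Then $e(x)\le C$. If $B_\rho(x)\cap Z=\emptyset$, then $1-|u(x)|+e(x)\le C\rho^{-2\al}$.
\item[(b)] Let $u$ be a solution in $B_3(x)$ and let $\ell$ be a layer. Then $\|u-\ell\|_{C^2(B_1(x))}\le C\|u-\ell\|_x$. The values at $x$ of $e$, $\xi$ and $T$ for $u$ and for $\ell$ differ by at most $C\|u-\ell\|_x^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
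The Poisson kernel of the extension satisfies $\int\nabla P_y\,dz=0$ and $|\nabla P_y(z)|\le Cy^{2\al-1}(y+|z|)^{-n-2\al}$. Since $2\al>1$, a bound $|u(x+z)-u(x)|\le C|z|/\rho$ implies $|\nabla U(x,y)|\le C/(\rho+y)$. In that case the integral in $e(x)$ is at most $C\rho^{-2\al}$. Interior estimates always give this bound with $\rho=1$.

Suppose that $u>b$ in $B_\rho(x)$; the case $u<-b$ is the same. There $v=1-u$ satisfies $(-\Delta)^\al v+\kappa_0v\le0$. Let $\chi\geq 0$ be smooth, equal to $0$ in $B_{1/2}$ and to $1$ outside $B_{3/4}$. Comparison with $2\chi((\cdot-x)/\rho)+C\rho^{-2\al}$ gives $v\le C\rho^{-2\al}$ in $B_{\rho/2}(x)$. Interior estimates at scale $\rho$ then give $|\nabla u|\le C/\rho$ in $B_{\rho/4}(x)$, and (a) follows.

The difference $v=u-\ell$ solves $(-\Delta)^\al v=qv$ in $B_2(x)$, with $q$ bounded in the Lipschitz norm. This gives the $C^2$ estimate. The gradient at $(x,y)$ of the extension of $v$ is then at most $C\min\{(1+y)^{2\al-1}\|v\|_x,(1+y)^{-1}\}$. We conclude by integrating in $y$.
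\end{proof}

The extension satisfies
$$\sum_{j=1}^n\partial_j\Big[y^a\big(\tfrac12|\nabla U|^2\delta_{ij}-U_iU_j\big)\Big]=\partial_y(y^aU_yU_i).$$
Integrating in $y$ and using \eqref{AC}, we find that $\dv T=0$ in $\Omega$. Directly from the definitions, for orthonormal vectors $v,v'$,
\begin{equation}\label{T}
|T|\le Ce,\qquad \tr T=ke+\xi,\qquad Tv\cdot v+Tv'\cdot v'\ge2F(u).
\end{equation}
For a layer with normal $v$, the identity $\dv T=0$ says that $\xi$ is constant. Hence $\xi=0$ and $T=e(I-v\otimes v)$, as in \cite{CS1}. Thus $|\xi|\le CD^{1/2}$ for every solution. Finally, testing $\dv T=0$ with $z-x$ in $B_r(x)$ gives
\begin{equation}\label{ident}
\sigma\omega_k\,\partial_r\Theta(x,r)=\frac1{r^{n}}\int_{B_r(x)}\xi+\frac1{c_\al r^{k}}\int_{\partial B_r(x)}\int_0^\infty y^a(\partial_rU)^2dy\,d\HH^k .
\end{equation}

\section{Exposed points of the interface}

A point of $Z$ is \emph{$\la$-exposed} if it lies on the boundary of an open ball of radius $\la$ disjoint from $Z$. We denote by $X_\la$ the set of these points. It grows when $\la$ decreases.

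\begin{lemma}\label{touch}
There exists $\la_0$ such that the following holds for $\la\ge\la_0$. Let $u$ be a solution in $B_{3\la}(p)$, with $B_\la(p)\cap Z=\emptyset$, and let $x\in Z\cap\partial B_\la(p)$. Then $D(x)\le C/\la$, and near $x$ the set $\partial Z$ is a $C^2$ hypersurface with curvatures bounded by $C/\la$.
\end{lemma}

\begin{proof}
Replacing $u$ by $-u$ and $F$ by $F(-\,\cdot)$ if necessary, we may assume that $u>b$ in the ball. Let $h$ be a smooth function equal to $|z-p|$ outside $B_{\la/8}(p)$, with $h\le\la/8$ inside, $|\nabla h|\le1$ and $|D^2h|\le C/\la$. For $\la/2\le s\le\la+1$ we set
$$\varphi_s=g(s-h),\qquad \ell_q(z)=g\big(s-h(q)-\nabla h(q)\cdot(z-q)\big).$$
We claim that, for every $q\in\R^n$,
\begin{equation}\label{bar}
\int|\varphi_s-\ell_q|\,|z-q|^{-n-2\al}dz\le C/\la .
\end{equation}
The arguments of $g$ in the two functions differ by at most $C|z-q|^2/\la$. Hence the region $|z-q|\le1$ contributes $C/\la$. The region $|z-q|\ge\la/8$ contributes $C\la^{-2\al}$.

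If $|\nabla h(q)|=1$, we integrate first in the direction $\nabla h(q)$ and use $\int g'=2$. The shell $|z-q|\sim2^i$ then contributes $C2^{i(1-2\al)}/\la$, which is summable. If $|\nabla h(q)|<1$, both arguments exceed $\la/4$ for $|z-q|\le\la/8$, and there $g'\le C\la^{-1-2\al}$. This proves \eqref{bar}.

Now $(-\Delta)^\al\ell_q(q)=-|\nabla h(q)|^{2\al}F'(\varphi_s(q))$, and $|F'(\varphi_s)|\le C\la^{-2\al}$ where $|\nabla h|<1$. Therefore
$$|(-\Delta)^\al\varphi_s+F'(\varphi_s)|\le C_0/\la\quad\mbox{in }\R^n.$$
Set $\psi_s=\varphi_s-2C_0/(\kappa_0\la)$. For $\la$ large, $\psi_s<-1$ outside $B_{2\la}(p)$, and $\psi_{\la/2}<u$ everywhere by Lemma \ref{point}(a). Also $\psi_s(x)\ge b=u(x)$ when $s\ge\la+C/\la$. So there is a first $s\le\la+C/\la$ for which $v=u-\psi_s\ge0$ vanishes at some point $x_*$. In $B_{3\la}(p)$ we have
\begin{equation}\label{vineq}
-(-\Delta)^\al v\le F'(u)-F'(\varphi_s)+C_0/\la\le C(v+1/\la).
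\end{equation}
At $x_*$ the left-hand side is nonnegative. If $|\varphi_s(x_*)|\ge b$, the middle term would be at most $-C_0/\la$. Hence $|\varphi_s(x_*)|<b$, and so $|s-|x_*-p||\le C$.

Given $q\in B_{2\la}(p)$, let $\beta$ be a fixed smooth bump supported in $\overline B_1(q)$, with $0\le\beta\le1=\beta(q)$. Let $t\le v(q)$ be the largest number such that $v\ge t\beta$. Evaluating \eqref{vineq} at a point of $\overline B_1(q)$ where $v=t\beta$, we get $\|v\|_q\le C(v(q)+1/\la)$. By \eqref{bar},
\begin{equation}\label{wh}
\|u-\ell_q\|_q\le C(v(q)+1/\la).
\end{equation}
We first take $q=x_*$. By Lemma \ref{point}(b), $u<b$ at the point of the ray from $p$ through $x_*$ which is at distance $s+C'/\la$ from $p$, for $C'$ large. That point is outside $B_\la(p)$, so $s\ge\la-C'/\la$. It follows that $v(x)\le C/\la$. Now \eqref{wh} with $q=x$ and Lemma \ref{point}(b) give both conclusions.
\end{proof}

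In a unit ball centered at a $\la_0$-exposed point, $\{|u|=b\}$ consists of at most two Lipschitz graphs. Hence, for a set $X$ of such points,
\begin{equation}\label{count}
\HH^k(X)\le C\m(X^1).
\end{equation}

\begin{lemma}\label{dens}
Let $x\in Z$, $r\ge1$, and let $u$ be a solution in $B_{2r}(x)$. Then $\m(B_r(x))\ge cr^k$. If moreover $\m(B_r(x))\le Mr^k$ and $r\ge r_0(M)$, then
$$\HH^k\big(X_{c_Mr}\cap B_{r/2}(x)\big)\ge c_Mr^k\quad\mbox{for some }c_M>0 .$$
\end{lemma}

\begin{proof}
Let $K$ be large, and suppose that $\la=r/K\ge\la_0$. We distinguish two cases.

Suppose first that $B_{2\la}(p)\cap Z=\emptyset$ for some $p\in B_{r/4}(x)$. For $w\perp x-p$ with $|w|\le\la/2$, we move a ball of radius $\la$ from the center $p+w$ towards $x+w$, until it touches $Z$. The final center is $z+\la\nu(z)$, with $z\in X_\la\cap B_{r/2}(x)$ and $\nu$ the normal to $\partial Z$. These centers project onto a disk of radius $\la/2$. The map $z\mapsto z+\la\nu(z)$ has bounded differential on $X_\la$, by Lemma \ref{touch}. Thus $\HH^k(X_\la\cap B_{r/2}(x))\ge c\la^k$.

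Otherwise, $B_{r/2}(x)$ contains $c_nK^n$ disjoint balls of radius $\la$ centered on $Z$.

Fix $K\ge1/c_n$. The first assertion is trivial for $r\le K\la_0$. It follows for all $r$ by induction on the scale, using \eqref{count} in the first case. Once it is known, the second case gives $\m(B_r(x))\ge cKr^k$. This is excluded by choosing $K$ large in terms of $M$.
\end{proof}

\begin{lemma}\label{tails}
Let $1\le t\le\rho$ and let $u$ be a solution in $A^{5\rho}$. Then
\begin{gather*}
\m(A)\le C\int_{A^2}F(u),\qquad |A\cap\{d\le t\}|\le Ct\,\m(A^{4\rho}),\\
\mu(A\cap\{d\ge t\})\le Ct^{1-2\al}\m(A^{4\rho})+C\rho^{-2\al}|A| .
\end{gather*}
In particular $\mu(A)\le C\m(A^{4\rho})+C\rho^{-2\al}|A|$.
\end{lemma}

\begin{proof}
Since $u$ is Lipschitz, $\int_{B_2(p)}F(u)\ge c$ whenever $d(p)\le1$. This gives the first bound. By Lemma \ref{dens}, a $2t$-separated subset of $Z\cap\overline{A^t}$ has at most $Ct^{-k}\m(A^{4\rho})$ points. This gives the second one. The third follows from the second and Lemma \ref{point}(a), by summing over the dyadic values of $d$.
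\end{proof}

The next lemma adapts the measure estimate of \cite{Sa0} to our setting.

\begin{lemma}\label{local}
For every $\eta\in(0,1)$ there exists $c_1>0$ with the following property. Let $\la\ge c_1^{-2}$, let $x_0\in X_\la$, and let $u$ be a solution in $B_{10\la}(x_0)$. Let $\Pi$ be the tangent hyperplane at $x_0$ to the touching ball. Then, for $0<\rho\le c_1\la$ and $z\in\Pi$ with $|z-x_0|\le3\rho$,
$$\HH^k\big(X_{c_1\la}\cap B_{\eta\rho}(z)\big)\ge c_1\rho^k .$$
\end{lemma}

\begin{proof}
We may assume that $x_0=0$ and that the ball is $B_\la(\la e_n)$. Then $Z^-=Z\cap\{x_n<\la\}$ lies in $\{x_n\le|x'|^2/\la\}$. Suppose that a paraboloid with Hessian $AI/\la$, $A\ge4$, lies above $Z^-$ and touches it at a point of $B_{\la/10}$, with slope at most $1$. That point is $(\la/A)$-exposed. So, if $\la/A\geq\la_0$, $\partial Z$ is there a graph whose Hessian is bounded by $C_*A/\la$, with $C_*$ universal.

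Let $G(s)=\min\{1-e^{\gamma(25-s)},0\}$, with $\gamma\geq1$, and set
$$f(x')=\frac{|x'|^2}\la+\frac{\rho^2}\la G(s),\qquad s=\frac{|x'-z'|^2}{\rho^2}.$$
The function $x_n-f(x')$ is positive at the origin, and it is nonpositive on $Z^-\cap\{s\ge25\}$. So it attains its maximum over $Z^-$ at a point $q$ with $s<25$. Since $G$ is concave, a paraboloid with $A=2+2G'(s)\le4G'(s)$ touches $Z^-$ from above at $q$.

The eigenvalue of $D^2f(q')$ in the direction $q'-z'$ is at most $(4-4\gamma s)G'(s)/\la$. It must be at least $-4C_*G'(s)/\la$. Choosing $\gamma$ large, we conclude that $|q'-z'|\le\eta\rho/10$. Moreover $q_n\ge f(q')\ge-C_\eta\rho^2/\la$.

Next, for $w\in B'_{\eta\rho/10}(z')$, we maximize $x_n-|x'|^2/\la-K|x'-w|^2/\la$ over $Z^-$. Comparing with the value at $q$, we see that for $K=K(\eta)$ large a maximum point satisfies $|x'-w|\le\eta\rho/4$ and $|x_n|\le C_\eta\rho^2/\la$. Thus it lies in $X_{c_1\la}\cap B_{\eta\rho}(z)$ if $c_1$ is small. If $\partial Z$ is locally the graph of $\phi$, then $w=x'+(x'-\la\nabla\phi(x')/2)/K$. This map has bounded differential at the maximum points, and the area formula concludes the proof.
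\end{proof}

\section{The compactness result}

Let $\eps_j\to0$ and let $u_j$ be solutions in $\eps_j^{-1}\Omega$. In this section we use the rescaled objects
$$e_j=\eps_j^{-1}e(\cdot/\eps_j),\quad T_j=\eps_j^{-1}T(\cdot/\eps_j),\quad D_j=D(\cdot/\eps_j),\quad Z_j=\eps_jZ,$$
where $e,T,D,Z$ are those of $u_j$. We also set $d_j=\dist(\cdot,Z_j)$, $\mu_j=e_j\,dx$ and $\m_j=\eps_j^{-1}\chi_{\{d_j\le\eps_j\}}dx$.

\begin{proposition}\label{comp}
Suppose that the measures $\mu_j$ are locally bounded in $\Omega$. Then, along a subsequence, $\mu_j\rightharpoonup\sigma\|V\|$ for a stationary integral $k$-varifold $V$, and $Z_j\to\spt\|V\|$ locally in the Hausdorff sense.
\end{proposition}

We pass to a subsequence such that $\mu_j\rightharpoonup\mu_\infty$ and $T_j\,dx\rightharpoonup S\mu_\infty$, where $S$ is a bounded symmetric matrix field. Let $\Sigma=\spt\mu_\infty$.

\begin{lemma}\label{rect}
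We have $Z_j\to\Sigma$, the set $\Sigma$ is $k$-rectifiable, and $\mu_\infty=\theta\HH^k|_\Sigma$. Almost everywhere, $S\ge0$, $S$ annihilates the normal to $\Sigma$, and $Sv\cdot v+Sv'\cdot v'\ge c_0>0$ for orthonormal $v,v'$.
\end{lemma}

\begin{proof}
By Lemmas \ref{dens} and \ref{tails}, $\mu_j(B_r(x))\ge cr^k$ for $x\in Z_j$ and $r\ge6\eps_j$. Away from $Z_j$ we have $e_j\to0$ uniformly. Hence $Z_j\to\Sigma$ and $\HH^k|_\Sigma\le C\mu_\infty$.

By Lemma \ref{tails}, $\mu_\infty$ is bounded by a constant times the limit of the potential part of $\mu_j$. So \eqref{T} gives the last inequality, and $S$ has rank at least $k$.

We now use \cite[Theorem 1.3]{ADHR} for the divergence operator. It states that, on a set of zero $k$-dimensional integral-geometric measure, the polar of a divergence-free matrix-valued measure has rank less than $k$ almost everywhere. Thus $\mu_\infty$ vanishes on such sets. The Besicovitch-Federer theorem gives the rectifiability and the form of $\mu_\infty$.

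Blowing up the identity $\dv(S\mu_\infty)=0$ shows that $S$ annihilates the normal. The other eigenvalues are then at least $c_0$.
\end{proof}

By contradiction, Lemma \ref{rect} has the following consequence in the original variables. Given $M,\delta>0$, there exists $L$ with this property. Let $r\ge L$, let $u$ be a solution in $B_{20r}(x)$, and suppose that $\mu(B_{10r}(x))\le Mr^k$. If $\zeta$ is supported in $B_{5r}(x)$, with $0\le\zeta\le M$ and $|\nabla\zeta|\le M/r$, then
\begin{equation}\label{pos}
\int\zeta\,T_{nn}\ge-\delta r^k,\qquad\int\zeta\,(Tv\cdot v+T_{nn}-c_0e)\ge-\delta r^k
\end{equation}
for all unit vectors $v\perp e_n$.

We blow up at a generic point of $\Sigma$ and take a diagonal sequence. In this way Proposition \ref{comp} is reduced to the \emph{flat case}: $\Omega=B_{100}$, $\Sigma=\{x_n=0\}$, and $\theta$ and $S$ are constant. We have to show that $S=I-e_n\otimes e_n$ and $\theta\in\sigma\mathbb N$. Indeed, $\dv(S\mu_\infty)=0$ is then the stationarity of $V$.

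In the flat case constants may depend on $\theta$, and we write $\eps=\eps_j$ and $\mathcal C_r=B'_r\times(-1,1)$. Let $\theta_j$, $N_j$ and $A_j$ be the integrals over $x_n\in(-1,1)$ of $e_j$, of $(T_j)_{nn}$, and of the horizontal $k\times k$ block of $T_j$. Then, in $B'_{10}$,
$$\theta_j\rightharpoonup\theta,\qquad N_j\rightharpoonup0,\qquad\dv A_j\to0\ \mbox{ uniformly}.$$

\begin{lemma}\label{noconc}
In the flat case,
$$\lim_{M\to\infty}\limsup_{L\to\infty}\limsup_{j\to\infty}\mu_j\big(\{x\in\mathcal C_{5/4}:\mu_j(B_{L\eps}(x))>M(L\eps)^k\}\big)=0 .$$
\end{lemma}

\begin{proof}
In this proof $x$ and $z$ denote points of $\R^k$. Fix $M>2\omega_k\theta+1$. For $z\in B'_4$, let $r_j(z)$ be the supremum of the radii $r\le1$ such that $\int_{B'_r(z)}\theta_j>Mr^k$, or $0$ if there is none. Then $r_j\to0$ uniformly. For a small universal $\eta$, define the $\eta$-Lipschitz function
$$\rho(x)=\max\Big\{L\eps/2,\ \sup_{z\in B_4'}\big(r_j(z)-\eta|x-z|\big)\Big\}.$$
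By the maximal inequality, the open set $O=\{\rho>L\eps/2\}\cap B'_2$ satisfies $|O|\le C/M$.

Let $\Phi\geq0$ be a mollifier supported in $B'_1$. For $z\in B_3'$ we set
$$\Phi_z(x)=\rho(x)^{-k}\Phi\Big(\frac{z-x}{\rho(x)}\Big),\qquad \bar f(z)=\int f\,\Phi_z\,dx .$$
The weight $\Phi_z$ is supported in $B'_{2\rho(z)}(z)$, so $\bar\theta_j\le CM$. Let $t_j$ be the part of $\theta_j$ that comes from $\{d_j\ge L\eps/2\}$. By Lemma \ref{tails}, $\int_{B_3'}\bar t_j\le CL^{1-2\al}+o(1)$.

\emph{Step 1: ellipticity.} Fix $z$ and let $r=\rho(z)$. We split $\Phi_z$ by a partition of unity in the variable $x_n$ at scale $r$. Since $\int_{B'_{10r}(z)}\theta_j\le CMr^k$, the lower density bound shows that at most $CM$ pieces come within distance $r$ of $Z_j$. To these we apply \eqref{pos}. The others are supported in $\{d_j\ge L\eps/2\}$. We obtain
$$\bar N_j\ge-\delta_L-C\bar t_j,\qquad \bar A_j+\bar N_jI\ge(c_0\bar\theta_j-\delta_L-C\bar t_j)I,$$
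where $\delta_L\to0$ as $L\to\infty$, for $M$ fixed. Since $\bar N_j\rightharpoonup0$, the first inequality bounds $\bar N_j$ in $L^1(B_2')$. So the error $\mathcal E=\delta_L+\bar t_j+|\bar N_j|$ satisfies
\begin{equation}\label{err}
\mathcal E\le CM,\qquad\limsup_{j\to\infty}\int_{B_2'}\mathcal E\le C(\delta_L+L^{1-2\al}).
\end{equation}
Given $Y\in C^1_c(B'_2;\R^k)$, we test $\dv A_j$ with the field $x\mapsto\int Y(x+\rho(x)w)\Phi(w)dw$. This gives
\begin{equation}\label{test}
\Big|\int\tilde A:DY\Big|\le o(1)\|Y\|_\infty,
\end{equation}
where
$$\tilde A(z)=\int A_j(x)\Big(I+\nabla\rho(x)\otimes\frac{z-x}{\rho(x)}\Big)\Phi_z(x)\,dx .$$
We have $|\tilde A-\bar A_j|\le C\eta\bar\theta_j$. Hence, for $\eta$ small, the symmetric part of $\tilde A$ is within $C\mathcal E$ of a symmetric matrix $B$ with $\frac{c_0}2\bar\theta_jI\le B\le C'\bar\theta_jI$.

\emph{Step 2: duality.} Let $f\in C^\infty_c(O)$, with $0\le f\le1$. Let $\varphi\in C^2(B'_3)$ solve Pucci's equation
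$$\min\big\{P:D^2\varphi\ :\ \tfrac{c_0}2I\le P\le C'I\big\}=f\ \mbox{ in }B_3',\qquad\varphi=0\ \mbox{ on }\partial B'_3 .$$
Take $p=2k$. The Alexandrov-Bakelman-Pucci and $W^{2,p}$ estimates \cite[Theorems 3.2 and 7.1]{CaC} give
$$\|D^2\varphi\|_{L^p(B'_2)}+\|\nabla\varphi\|_{L^\infty(B_2')}\le C|O|^{1/p}.$$
Let $\zeta\in C^\infty_c(B_2')$ be a cut-off function equal to $1$ in $B'_{3/2}$. Using $\bar\theta_jf\le B:D^2\varphi$, and \eqref{test} with $Y=\zeta\nabla\varphi$, we get
$$\int\zeta f\bar\theta_j\le C|O|^{1/p}+C\|\mathcal E\|_{L^{p'}(B_2')}+o(1).$$
We let $f$ increase to $\chi_O$. If $x\in B'_{5/4}$ and $r_j(x)\ge L\eps$, then $z\mapsto\Phi_z(x)$ has integral $1$ and is supported in $O\cap B'_{3/2}$. Therefore
$$\int_{B'_{5/4}\cap\{r_j\ge L\eps\}}\theta_j\le CM^{-1/p}+C\|\mathcal E\|_{L^{p'}(B_2')}+o(1),$$
and \eqref{err} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{comp}]
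We are in the flat case.

\emph{Step 1: $\int_{\mathcal C_1}D_j\,d\m_j\to0$.} Along a subsequence, the distribution of $D_j$ under $\m_j|_{\mathcal C_2}$ converges to a finite measure $\beta$ on a compact interval. Fix $\delta$ and $M$, and for $L$ large set
$$Y_j=\{x\in\mathcal C_1:\ d_j\le\eps,\ D_j\ge\delta,\ \mu_j(B_{L\eps}(x))\le M(L\eps)^k\}.$$
Take a maximal $(L\eps/2)$-separated set $\{p_i\}\subset Y_j$. The balls $B_{L\eps/2}(p_i)$ cover $Y_j$, and each has $\m_j$-measure at most $CM(L\eps)^k$.

The balls $B_{L\eps/4}(p_i)$ are disjoint. By Lemmas \ref{dens} and \ref{touch} and by \eqref{count}, each of them contains a set of $\m_j$-measure at least $c_M(L\eps)^k$ on which $D_j\le C_M/L$. On that set we also have $D_j\ge\delta(1+L)^{-n-2\al}$, by \eqref{shift}. Hence
$$\limsup_{j\to\infty}\m_j(Y_j)\le C_M\,\beta\big((0,C_M/L]\big),$$
and the right-hand side tends to $0$ as $L\to\infty$. Lemma \ref{noconc}, together with the first bound in Lemma \ref{tails}, now gives $\m_j(\mathcal C_1\cap\{D_j\ge\delta\})\to0$.

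\emph{Step 2: the stress.} By Step 1 and \eqref{shift}, $\eps^{-1}\int_{\mathcal C_{1/2}\cap\{d_j\le L\eps\}}D_j\to0$ for every $L$. The set $\{d_j\ge L\eps\}$ carries energy at most $CL^{1-2\al}+o(1)$. Let $v_j(x)$ be the normal of an almost optimal layer in the definition of $D_j(x)$. Then Lemma \ref{point}(b) gives
$$T_j-e_j(I-v_j\otimes v_j)\to0\quad\mbox{in }L^1(\mathcal C_{1/2}).$$
Since $N_j\rightharpoonup0$, we deduce that $v_j\otimes v_j\to e_n\otimes e_n$ in $\mu_j$-measure. So $S=I-e_n\otimes e_n$, and $A_j-\theta_jI\to0$ in $L^1(B'_{1/2})$. Since also $\theta_j\ge0$ and $\dv A_j\to0$ in $L^1$, Allard's strong constancy lemma (\cite{A}, or \cite[Lemma 2.1]{ADHR}) gives $\theta_j\to\theta$ in $L^1(B'_{1/4})$.

\emph{Step 3: integrality.} Fix $L$ large. Call a point $x$ \emph{good} if $d_j(x)\le L\eps$ and, in $B_{20L\eps}(x)$, the functions $u_j(\cdot/\eps)$ and $\eps e_j$ are within $L^{-2}$ of those of a layer with normal $\pm e_n$. The zero set of this layer is then within $2L\eps$ of $x$. By Step 2, the points which are not good carry energy at most $CL^{1-2\al}+o(1)$. So there is a vertical line on which $\theta_j=\theta+o(1)$, and on which these points contribute at most $CL^{1-2\al}+o(1)$.

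On this line, consider the zeros of the layers attached to the good points. Two of them are either within $\eps$ of each other or more than $8L\eps$ apart. Hence the good points are covered by disjoint intervals of length $6L\eps$ centered at such zeros. Each interval carries energy $\sigma+O(L^{1-2\al})$. Thus $\dist(\theta,\sigma\mathbb N)\le CL^{1-2\al}$, and we let $L\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We return to the original variables, and we set
$$\DD(x,r)=\int_{B_r(x)}D\,d\m .$$
This quantity controls the discrepancy.

\begin{lemma}\label{disc}
There exists $\gamma=\gamma(n,\al)>0$ with the following property. Let $u$ be a solution in $B_{4r}(x)$, $r\geq1$, with $\mu(B_{2r}(x))\le Mr^k$. If $\DD(x,2r)\le\eta r^k$ and $\eta\ge1/r$, then $\int_{B_r(x)}|\xi|\le C_M\eta^\gamma r^k$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Let $t=\eta^{-1/(4n+8)}$. By \eqref{shift}, $\int_{B_r(x)\cap\{d\le t\}}D\le Ct^{2n+2}\eta r^k$. We use $|\xi|\le CD^{1/2}$ on this set and $|\xi|\le e$ outside it. Lemma \ref{tails} and the Cauchy-Schwarz inequality give
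$$\int_{B_r(x)}|\xi|\le C_M\big(t^{n+2}\eta^{1/2}+t^{1-2\al}\big)r^k.\qedhere$$
\end{proof}

For $x\in Z$, we say that $(x,r)$ is \emph{$\tau$-flat} if $Z\cap B_r(x)$ lies within distance $\tau r$ of a hyperplane through $x$. For any $x$, we say that $(x,r)$ is \emph{$M$-admissible} if $u$ is a solution in $B_{40r}(x)$ and $\Theta(y,r)\le M$ whenever $|y-x|\le20r$. We need four consequences of Proposition \ref{comp}.

\begin{lemma}\label{soft}
Let $N\ge1$ be an integer and let $M>0$.
\begin{itemize}
\item[(a)] Given $K$, there exists $L$ such that the following holds. If $r\ge L$, $u$ is a solution in $B_{2r}(x)$, and $\Theta(x,r)\le M$, then $\Theta(x,s)\le\Theta(x,r)+\frac1{16}$ for $r/K\le s\le r$.
\item[(b)] There exist $\tau$ and $L_1$ such that the following holds. Suppose that $r\ge L_1$, $u$ is a solution in $B_{2r}(x)$, $(x,r)$ is $\tau$-flat, and $\Theta(x,r)\le N+\frac34$. Then $\Theta(y,s)\le N+\frac18$ whenever $B_s(y)\subset B_{r/2}(x)$ and $s\ge r/100$.
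\item[(c)] Given $\tau_0\in(0,\frac12)$, there exists $\kappa\in(0,1)$ such that the following holds. Suppose that $r\ge\kappa^{-2}$, $u$ is a solution in $B_{4r}(x)$, and $\mu(B_{3r}(x))\le Mr^k$. Then, for some $\rho\in[\kappa r,r/100]$, the set $B_r(x)\cap\{d\le1\}$ is covered by at most $C_M(r/\rho)^k$ balls $B_{2\rho}(x_i)$, with $x_i\in Z\cap B_{r+1}(x)$. Moreover $(x_i,32\rho)$ is $\tau_0$-flat, except for at most $\frac14(r/2\rho)^k$ indices. The constant $C_M$ does not depend on $\tau_0$.
\item[(d)] Given $\tau>0$, there exists $K$ such that the following holds. Let $x\in Z$, $r\ge K$, and let $u$ be a solution in $B_{4Kr}(x)$. Suppose that $\Theta(x,s)\le N+\frac18$ for $r\le s\le Kr$, that $(x,s)$ is not $\tau$-flat for some $s\in[r/2,r]$, and that $\dist(x,X_{Kr})\le4r$. Then, for some $\rho\in[r/K,r]$, the pair $(y,\rho)$ is $(N-\frac34)$-admissible for all $y\in B_{15r}(x)$.
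\end{itemize}
\end{lemma}

\begin{proof}
In each case we take a sequence of counterexamples, translate $x$ to $0$, and rescale by $r\to\infty$. Let $V$ be the limit given by Proposition \ref{comp}. Part (a) follows from the monotonicity formula for $V$. In (b) we also let $\tau\to0$. By the constancy theorem, $V$ is then a hyperplane in $B_1$, with integer multiplicity at most $N$, and this contradicts the failure of (b).

For (c) we let $\kappa\to0$. Let $H_\rho$ be the set of points of $\spt\|V\|\cap\overline B_2$ at which $\spt\|V\|$ is not $(\tau_0/8)$-flat at scale $64\rho$. Tangent planes exist almost everywhere and the density is at least one, so $\|V\|(H_\rho)\to0$ as $\rho\to0$. For $\rho$ fixed, take as $\{x_i\}$ a maximal $\rho$-separated subset of the relevant part of $Z_j$. Its cardinality is bounded by Lemma \ref{dens}.

If $(x_i,32\rho)$ is not $\tau_0$-flat and $j$ is large, then $\spt\|V\|\cap B_{\tau_0\rho}(x_i)\subset H_\rho$. These balls are disjoint, and each has mass at least $c(\tau_0\rho)^k$. So a small fixed $\rho$ satisfies the conclusion for all large $j$, a contradiction.

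For (d) we let $K\to\infty$. Then $V$ is defined in $\R^n$ and has density at infinity at most $N+\frac18$. Its support lies in a closed half-space and touches the boundary hyperplane $\Pi$. By the strong maximum principle of Solomon and White \cite{SW}, the support contains $\Pi$. We subtract $\Pi$ and repeat the argument. We find $V=q|\Pi|+V'$, where $q\ge1$ and $V'$ is a stationary integral varifold whose support is disjoint from $\Pi$.

The lack of flatness gives $V'\ne0$. So the density of $V'$ at infinity lies between $1$ and $N+\frac18-q$. It follows that $V$ has density at most $N-\frac78$ at every point. By monotonicity and upper semicontinuity, its density ratios in closed balls of some small fixed radius are less than $N-\frac34$, uniformly for centers in $B_{40}$. This is again a contradiction.
\end{proof}

\begin{proposition}\label{ind}
For every integer $N\ge0$ there exist $\delta_N,C_N,L_N>0$ with the following property. If $R\ge1$ and $(x,R)$ is $(N+\frac14)$-admissible, then
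$$\DD(x,R)\le C_NR^{k-\delta_N},$$
and $\Theta(y,s)\le N+\frac12$ for $y\in B_{4R}(x)$ and $L_N\le s\le R$.
\end{proposition}

\begin{proof}
If $N=0$ and $R$ is large, Proposition \ref{comp} gives $Z\cap B_{10R}(x)=\emptyset$. The statement then follows from Lemma \ref{point}(a).

Let $N\ge1$ and assume the statement for $N-1$. Unlabelled constants may depend on $N$, but not on the three parameters $\tau_0,\delta,L$. These will be chosen in this order, the first two small and the last one large. Let $\kappa$ be given by Lemma \ref{soft}(c), with $M$ depending only on $N$. We require that $\kappa^\delta\ge\frac12$ and $L\geq\kappa^{-1}$. Consider the following property.

\smallskip
\noindent $(P_{R_0})$ \emph{If $1\le r\le R_0$, $u$ is a solution in $B_{2r}(x)$, $(x,r)$ is $\tau_0$-flat and $\Theta(x,r)\le N+\frac34$, then $\DD(x,r/16)\le C_2(L/r)^\delta r^k$.}
\smallskip

Since $D$ is bounded, Lemma \ref{tails} gives $(P_L)$ for some $C_2$ depending only on $N$. We assume $(P_{R_0})$. In Steps 1 and 2 we deduce the proposition for $R\le R_0$, and in Steps 3 and 4 we deduce $(P_{2R_0})$. This will complete the proof.

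\smallskip
\emph{Step 1: decay while the density is controlled.} Let $L\le\rho_*\le r\le R_0$ and let $u$ be a solution in $B_{6r}(z)$. Suppose that $\Theta(y,s)\le N+\frac12$ for $y\in B_{4r}(z)$ and $\rho_*\le s\le r$. We claim that
\begin{equation}\label{step1}
\DD(z,r)\le C_3(\rho_*/r)^\delta r^k,
\end{equation}
with $C_3$ depending only on $N$. This is trivial for $r\le\rho_*/\kappa$, because $\kappa^\delta\ge\frac12$.

For larger $r$ we argue by induction on the scale, using the covering of Lemma \ref{soft}(c). By $(P_{R_0})$, the flat balls contribute at most $C(L/\rho)^\delta r^k\le2C(\rho_*/r)^\delta r^k$. By induction, the other balls contribute at most $\frac14C_3(\rho_*/\rho)^\delta r^k\le\frac12C_3(\rho_*/r)^\delta r^k$. So \eqref{step1} holds if $C_3\ge4C$.

\smallskip
\emph{Step 2: the density stays controlled.} Let $(x,R)$ be $(N+\frac14)$-admissible, with $L\le R\le R_0$. Consider the compact set
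$$\mathcal F=\big\{(y,s):\ |y-x|\le20R,\ L\le s\le R,\ \Theta(y,s)\ge N+\tfrac12\big\}.$$
Let $J\ge128$ be a large number, depending on $\delta$. By Lemma \ref{soft}(a), for $L$ large we have $s\le R/J^3$ on $\mathcal F$.

Suppose that $\mathcal F$ has a point with $|y-x|\le4R$. Let $(y_*,s_*)$ maximize $\sqrt{s/R}-|y-x|/R$ on $\mathcal F$. Then $|y_*-x|\le5R$. Moreover, every $(y,s)\in\mathcal F$ with $|y-y_*|\le8r$ satisfies $s\le2s_*+128r^2/R$.

So, for $Js_*\le r\le R/J$, we can apply Step 1 at $(y_*,2r)$, with $\rho_*=2s_*+128r^2/R$. Lemma \ref{disc} gives
$$r^{-k}\int_{B_r(y_*)}|\xi|\le C\Big(\frac{s_*}r+\frac rR\Big)^{\gamma\delta}.$$
We integrate \eqref{ident} over this range of radii. For $J$ large,
$$\Theta(y_*,Js_*)\le\Theta(y_*,R/J)+C\delta^{-1}J^{-\gamma\delta}\le\Theta(y_*,R/J)+\tfrac1{16}.$$
Lemma \ref{soft}(a) covers the two ranges $[R/J,R]$ and $[s_*,Js_*]$. We get $\Theta(y_*,s_*)\le N+\frac14+\frac3{16}$, a contradiction.

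This proves the second assertion of the proposition for $R\le R_0$. Step 1 with $\rho_*=L$ now gives
\begin{equation}\label{Q}
\DD(x,R)\le C(L/R)^\delta R^k
\end{equation}
for every $(N+\frac14)$-admissible pair with $1\le R\le R_0$. For $R\le L$ this bound is trivial.

\smallskip
\emph{Step 3: most of a flat interface is close to exposed points.} Let $(x_0,R)$ satisfy the hypotheses of $(P_{2R_0})$, with $R\ge L$. We fix $\tau$ and $L_1$ as in Lemma \ref{soft}(b). We are free to decrease $\tau$ and to increase $L_1$, depending only on $N$. For $x\in Z\cap B_{R/4}(x_0)$ define
$$r(x)=\inf\{r\ge L_1:\ (x,s)\mbox{ is $\tau$-flat for all }s\in[r,R/8]\}.$$
For $L$ large, $r(x)\le\tau_1R$, where $\tau_1=2\tau_0/\tau$. Applying Lemma \ref{soft}(b) at $(x_0,R)$, and then repeatedly at $x$, we obtain
\begin{equation}\label{flatdens}
\Theta(x,s)\le N+\tfrac18\quad\mbox{for }r(x)\le s\le R/8 .
\end{equation}
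Let $c_1$ be given by Lemma \ref{local}, for a small dimensional $\eta$. For $\la\le R/100$ we define two $1$-Lipschitz functions and a set:
\begin{gather*}
\tilde r(p)=\sup_x\big(r(x)-|p-x|\big),\qquad\rho_\la(p)=\min\{c_1\la,\dist(p,X_\la)\},\\
W_\la=\{p\in B_{R/8+\la}(x_0):\ d(p)\le1,\ \tilde r(p)\le\rho_\la(p)\}.
\end{gather*}
The sets $W_\la$ shrink when $\la$ decreases. We claim that, for some $\beta\in(0,1)$ depending only on $N$,
\begin{equation}\label{pack}
\m(W_\la)\le C(\la/R)^\beta R^k .
\end{equation}

Let $c_2\le\frac12$ be small, let $p\in W_{c_2\la}$, and write $\rho=\rho_\la(p)$. Take $x\in Z$ with $|x-p|\le1$. Then $\rho\ge\tilde r(p)\ge r(x)-1$. So $(x,3\rho)$ is $\tau$-flat, and $\m(B_\rho(p))\le C\rho^k$ by \eqref{flatdens}. We show that
\begin{equation}\label{new}
\HH^k\big(X_{c_2\la}\cap B_{\rho/10}(p)\big)\ge c\rho^k .
\end{equation}
If $\rho=c_1\la$, this is Lemma \ref{dens}. Otherwise there is a point of $X_\la$ at distance $\rho$ from $p$, and we apply Lemma \ref{local} there. It shows first that the disk of radius $\rho$ in $\Pi$ is within $\eta\rho$ of $Z$. Hence this disk is within $(\eta+3\tau)\rho$ of a hyperplane through $x$. For $\eta,\tau$ small and $L_1$ large, this forces $\dist(p,\Pi)\le\rho/20$. We then get \eqref{new} from Lemma \ref{local}, taking as $z$ the projection of $p$ on $\Pi$.

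Since $p\in W_{c_2\la}$, \eqref{new} implies that $\tilde r(p)\le\rho/10$. Let $q$ be within distance $1$ of the set in \eqref{new}. Then $|q-p|<\rho/5$, so $\tilde r(q)\le3\rho/10\le\rho_\la(q)$, and $q\in W_\la$. On the other hand $\dist(q,X_{c_2\la})\le1<\tilde r(q)$, so $q\notin W_{c_2\la}$. By \eqref{count},
$$\m(B_\rho(p))\le C\,\m\big(B_{\rho/5}(p)\cap W_\la\setminus W_{c_2\la}\big).$$
Vitali's lemma gives $\m(W_{c_2\la})\le C\m(W_\la\setminus W_{c_2\la})$. That is, $\m(W_{c_2\la})\le\frac C{1+C}\m(W_\la)$, and \eqref{pack} follows by iteration.

\smallskip
\emph{Step 4: proof of $(P_{2R_0})$.} For each $y\in Z\cap B_{R/16+1}(x_0)$, choose a point $x$ which maximizes $r(x)-|x-y|/2$ up to an error $1$. Then $|x-y|\le2r(x)$, and $\tilde r\le3r(x)$ in $B_{r(x)}(x)$. By Vitali's lemma we can select such points $x_i$, with $r_i=r(x_i)$, so that the balls $B_{r_i}(x_i)$ are disjoint and the balls $B_{15r_i}(x_i)$ cover $B_{R/16}(x_0)\cap\{d\le1\}$. Set
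$$\Lambda_i=\max\Big\{3r_i/c_1,\ \sup\{\la\le R/100:\dist(x_i,X_\la)\le4r_i\}\Big\}.$$
If $\Lambda_i<\la\le R/100$, then $B_{r_i}(x_i)\cap\{d\le1\}\subset W_\la$. By Lemma \ref{dens} and \eqref{pack},
\begin{equation}\label{pack2}
\sum_{\Lambda_i<\la}r_i^k\le C(\la/R)^\beta R^k .
\end{equation}
For $\la>R/100$ the same bound follows from $\m(B_{R/8}(x_0))\le CR^k$. Let $K>\max\{3/c_1,L_1\}$ be as in Lemma \ref{soft}(d). We split the indices into two classes.

\emph{First class: $\Lambda_i\le Kr_i$.} By Lemma \ref{soft}(b) at $(x_i,100r_i)$, the pair $(y,r_i)$ is $(N+\frac14)$-admissible for all $y\in B_{15r_i}(x_i)$. Since $r_i\le\tau_1R\le R_0$, \eqref{Q} gives $\DD(x_i,15r_i)\le CL^\delta r_i^{k-\delta}$. We group the $r_i$ by their dyadic size $t$ and use \eqref{pack2}. For $\delta\le\beta/2$, this class contributes at most
$$CL^\delta\sum_{t\le2\tau_1R}t^{-\delta}(t/R)^\beta R^k\le C\tau_1^{\beta/2}(L/R)^\delta R^k .$$
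We now fix $\tau_0$ so small that $C\tau_1^{\beta/2}\le C_2/2$.

\emph{Second class: $\Lambda_i>Kr_i$.} We claim that
\begin{equation}\label{second}
\DD(x_i,15r_i)\le C\Lambda_i^{-\delta'}r_i^k,
\end{equation}
for some $\delta'\in(0,\beta/2]$ depending only on $N$. There is a $(\Lambda_i/2)$-exposed point within distance $4r_i$ of $x_i$. If $r_i^{2n+4}\le\Lambda_i$, Lemma \ref{touch} and \eqref{shift} give $D\le C\Lambda_i^{-1/2}$ in $B_{15r_i}(x_i)$, and \eqref{second} follows.

Suppose that $r_i^{2n+4}>\Lambda_i$. If $r_i<K$, then $\Lambda_i$ is bounded and \eqref{second} is trivial. If $r_i\ge K$, the definition of $r(x_i)$ and \eqref{flatdens} allow us to apply Lemma \ref{soft}(d). The statement for $N-1$ then gives $\DD(x_i,15r_i)\le Cr_i^{k-\delta_{N-1}}$, which implies \eqref{second}.

Grouping the $\Lambda_i$ dyadically and using \eqref{pack2}, we see that this class contributes at most $CR^{k-\delta'}$. For $\delta\le\delta'$ and $L$ large, this is at most $\frac12C_2(L/R)^\delta R^k$. Adding the two classes, we obtain $(P_{2R_0})$.
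\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $R\ge100$, since $e$ is bounded. For some $N=N(M)$, the pair $(x,R/100)$ is $(N+\frac14)$-admissible for all $x\in B_{3R}$. By Proposition \ref{ind}, $\Theta(x,s)\le N+\frac12$ for these $x$ and $L_N\le s\le R/100$. For the remaining radii the bound on $\Theta$ is immediate.

We can now apply Proposition \ref{ind} with $N+1$ at all these scales. It gives $\DD(x,s)\le Cs^{k-\delta_{N+1}}$ for $x\in B_{2R}$ and $1\le s\le R/100$. The bound on $\int|\xi|$ follows from Lemma \ref{disc}, and from a covering when $r\geq R/200$. Finally \eqref{ident} gives $\partial_r\Theta(x,r)\ge-Cr^{-1-\delta}$.
\end{proof}

\section{Proofs of Theorems \ref{cones} and \ref{gap}}

\begin{proof}[Proof of Theorem \ref{cones}]
The quantity $\liminf_{r\to\infty}\Theta(x,r)$ does not depend on $x$. If it is infinite there is nothing to prove. Otherwise we apply Theorem \ref{main} along a sequence $R\to\infty$, with a fixed $M$. We find that $\Theta(x,r)-Cr^{-\delta}$ is nondecreasing in $[1,\infty)$ for every $x$. This gives the limit and the upper bound.

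By Proposition \ref{comp}, every blow-down is a stationary integral varifold. Its density ratio at the origin equals $\Theta_\infty$ at all radii, so it is a cone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
If $Z=\emptyset$, then $u\equiv\pm1$ by Lemma \ref{point}(a). Otherwise the blow-down cones contain the origin. By Allard's regularity theorem they are hyperplanes of multiplicity one, if $\eta_n$ is small. Hence $\Theta_\infty=1$.

\emph{Step 1: for some $\delta_1\in(0,1)$, $|\Theta(x,r)-1|\le Cr^{-\delta_1}$ for all $x\in Z$ and $r\ge1$.} Only the lower bound for large $r$ is missing. By Lemmas \ref{dens} and \ref{touch}, there is $p\in Z\cap B_{\sqrt r}(x)$ with $D(p)\le Cr^{-1/2}$. Let $t$ be a small power of $r$. By Lemma \ref{point}(b) and \eqref{shift}, comparison with a layer gives $\Theta(p,t)\ge1-Ct^{1-2\al}$. We conclude by using the monotonicity formula between the radii $t$ and $r-\sqrt r$, and the inclusion $B_{r-\sqrt r}(p)\subset B_r(x)$.

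\emph{Step 2: the direction at infinity.} Let $Q=\int_0^\infty y^a\nabla_xU\otimes\nabla_xU\,dy$. By \eqref{ident} and Step 1,
$$\int_{B_r(x)}Q(z)(z-x)\cdot(z-x)\,dz\le Cr^{k+2-\delta_1}\quad\mbox{for }x\in Z,\ r\geq1 .$$
We use this bound with two centers $x,\bar x\in Z$ such that $|x-\bar x|\le r$. It shows that the matrix $Q_r(x)=r^{-k}\int_{B_r(x)}Q$ satisfies $Q_r(x)v\cdot v\le Cr^{-\delta_1}$ for $v=(\bar x-x)/r$.

By Step 1 and Proposition \ref{comp}, $Z\cap B_r(x)$ is $o(r)$-close to a hyperplane in the Hausdorff distance, uniformly in $x\in Z$. So we can choose $k$ almost orthogonal vectors $v$ as above, of length at least $\frac12$. They span a hyperplane $H_r(x)$ on which $Q_r(x)\le Cr^{-\delta_1}$.

On the other hand, $\tr Q=c_\al(e-\xi)$ gives $\tr Q_r(x)\ge c$ for large $r$. Also $Q_r(x)\le2^kQ_s(x)$ for $r\le s\le2r$. Hence the angle between $H_r(x)$ and $H_s(x)$ is at most $Cr^{-\delta_1/2}$. It follows that $H_r(x)$ converges as $r\to\infty$, uniformly in $x$. The same comparison between two centers shows that the limit does not depend on $x$. We may assume that it is $\{x_n=0\}$.

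Consequently, for every $\eta>0$ there is $C_\eta$ such that $|x_n-\bar x_n|\le\eta|x'-\bar x'|+C_\eta$ for all $x,\bar x\in Z$. So $Z$ lies within distance $C_\eta$ of the graph of the $\eta$-Lipschitz function
$$h(x')=\sup_{z\in Z}\big(z_n-\eta|x'-z'|\big).$$
On each side of this graph, $u$ tends uniformly to $1$ or to $-1$ with the distance. Both signs occur, because $u$ is close to a layer in arbitrarily large balls. We may assume that the limit is $1$ on the upper side.

\emph{Step 3: sliding.} Fix $v$ with $v_n>\eta|v'|$, and let $w_t=u(\cdot+tv)-u$. We use the following principle. Suppose that $w_t<0$ only where $u$ and $u(\cdot+tv)$ are both larger than $b$ or both smaller than $-b$. Then $w_t\ge0$. Otherwise, a limit of translates of $w_t$ would attain a negative minimum. At that point its fractional Laplacian is nonpositive, while the equation and $F''\ge\kappa_0$ make it positive.

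This principle applies for all large $t$. Let $t_*$ be the infimum of the $t>0$ such that $w_s\ge0$ for all $s\ge t$, and suppose that $t_*>0$. Then $w_{t_*}$ has a positive lower bound in every strip $\{|x_n-h(x')|\le C\}$. Indeed, if not, the strong maximum principle would give a limit of translates of $u$ which is $t_*v$-periodic and tends to $\pm1$ in the directions $\pm v$. So the principle applies for all $t$ close to $t_*$, a contradiction.

Thus $\partial_vu\ge0$. Since $\eta$ is arbitrary, this holds whenever $v_n>0$, and $u$ depends only on $x_n$. It increases from $-1$ to $1$, with positive derivative by the strong maximum principle. By the uniqueness of $g$, it is a layer.
\end{proof}

\end{document}
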